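\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{OP}{Open Problem}
\numberwithin{equation}{section}

\title{\bf Maximal intermittency for a passive vector with pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
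\maketitle

\begin{abstract}
We prove anomalous scaling for the linear pressure model of turbulence, in which a divergence-free vector field on $\R^d$ is advected by the Kraichnan velocity field. For every dimension $d\ge2$ and every roughness exponent $\xi\in(0,2)$, the inertial-range exponents of the stationary solution satisfy
\[
 \zeta_2\ge 2-\xi\qquad\text{and}\qquad\lim_{p\to\infty}\zeta_p/p=-d/2 .
\]
The slope $-d/2$ is the smallest that the energy inequality permits. In particular, the structure functions of high order blow up at every fixed separation as the viscosity vanishes, while those of second order stay bounded.

Along the way we show that transport with pressure, by incompressible velocities, can approximate every unitary dilation. A change of measure in a moving frame then carries energy down through the inertial range at a bounded cost per scale.\\

\noindent{\it Keywords.} Kraichnan model, passive vector, anomalous scaling, intermittency.\\
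\noindent{\it AMS 2020 subject classification.} Primary 60H15, 76F55; Secondary 35R60, 93B05.
\end{abstract}

\section{Introduction}

Fix $d\ge2$ and $\xi\in(0,2)$. For a viscosity $\kappa>0$, consider the system
\begin{equation}\label{LPM}
 \partial_t w+(\dot W\cdot\nabla)w+\nabla\pi=\kappa\Delta w+\dot F,
 \qquad \nabla\cdot w=0\qquad\text{on $\R\times\R^d$},
\end{equation}
in the sense of Stratonovich. The unknowns are the vector field $w$ and the pressure $\pi$. The velocity $\dot W$ is Kraichnan's \cite{Kr}. It is centered, Gaussian and white in time, with spatial covariance $C_1$, where
\begin{equation}\label{cov}
 C_m(x):=\int_{\R^d}\e^{iq\cdot x}\,\Pi_q\,\mu_m(q)\,\d q,\qquad
 \mu_m(q):=\frac{1}{(m^2+|q|^2)^{(d+\xi)/2}},\qquad
 \Pi_q:=I-\frac{q\otimes q}{|q|^2}.
\end{equation}

Let $H$ be the real Hilbert space of divergence-free fields in $L^2(\R^d;\R^d)$, and let $\cS$ be the set of $f\in H$ with $\widehat f\in C_c^\infty(\R^d\setminus\{0\})$. The force acts at large scales:
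\[
 \dot F(t,x):=\sum_i\int_{\R^d}\rho_i(x-z)\,\dot\beta_i(t,z)\,\d z .
\]
Here the sum is finite, $\rho_i\in\cS$, $\rho_1\neq0$, and the $\dot\beta_i$ are space-time white noises that are independent of one another and of $W$.

Let $U_{s,t}$ be the solution operator of \eqref{LPM} with $F=0$, and put $U_t:=U_{0,t}$. This is a random contraction of $H$; see \S\ref{sec:prelim}. The \emph{stationary solution}, at time $0$, is given by Duhamel's formula,
\begin{equation}\label{stat}
 \la w,\phi\ra:=\sum_i\int_{(-\infty,0)\times\R^d}
 \la U_{s,0}[\rho_i(\cdot-z)],\phi\ra\,\beta_i(\d s\,\d z).
\end{equation}
Given $W$, this is a Wiener integral, and Proposition \ref{pr:upper} shows that it converges. Let $G_r$ be the centered Gaussian density with covariance $r^2I$. Put $w_r:=G_r*w$ for $r>0$, and $w_0:=w$. The \emph{structure functions} at resolution $r\ge0$ are
\[
 S_p^\kappa(r,y):=\E\left(|w_r(y)-w_r(0)|^p\right).
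\]
The dissipation scale is $\kappa^{1/\xi}$. Accordingly, the lower and upper \emph{inertial-range exponents} are
\[
 \underline\zeta_p:=\liminf_{\substack{r\downarrow0\\ 0<\kappa\le r^\xi}}
 \frac{\log S^\kappa_p(r,re_1)}{\log r},\qquad
 \overline\zeta_p:=\limsup_{\substack{r\downarrow0\\ 0<\kappa\le r^\xi}}
 \frac{\log S^\kappa_p(r,re_1)}{\log r}.
\]
Dimensional analysis predicts the value $p(2-\xi)/2$. The scaling is called \emph{anomalous} when the exponents are not linear in $p$.

The system \eqref{LPM} is known as the linear pressure model. It was put forward as a linear model of turbulence that retains both the energy balance and the nonlocal pressure of the Navier--Stokes equations \cite{AAR,AP,BBT}. Indeed, one obtains those equations upon replacing $\dot W$ by $w$. Arad and Procaccia \cite{AP}, Adzhemyan, Antonov, and Runov \cite{AAR}, and Arponen \cite{Ar} analyzed the closed equation for the pair correlation, whose isotropic exponent is the dimensional one. Anomalous scaling at higher orders is predicted by formal renormalization-group expansions in small $\xi$ \cite{AAR}; see also \cite{AAGK}. To the best of our knowledge it has not been proved for any $(d,\xi)$. Nor do such expansions determine how the exponents behave as $p\to\infty$ with $\xi$ fixed.

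Our main result answers both questions.

\begin{theorem}\label{th:stat}
For every $\varepsilon>0$ there exist $p_0<\infty$ and $r_*>0$ such that, for each $p\ge p_0$,
\begin{equation}\label{main}
 r^{-p(\frac d2-\varepsilon)}\lesssim S_p^\kappa(r,y)\lesssim r^{-pd/2}
 \qquad\text{uniformly for $0<\kappa^{1/\xi}\le r\le r_*\wedge|y|$.}
\end{equation}
On the other hand, for each $\nu\in(0,2-\xi)$,
\begin{equation}\label{second}
 S_2^\kappa(r,y)\lesssim 1\wedge|y|^{\nu}
 \qquad\text{uniformly for $\kappa>0$, $r\ge0$, and $y\in\R^d$.}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
We have $\underline\zeta_2\ge2-\xi$ and
\[
 \lim_{p\to\infty}\underline\zeta_p/p=\lim_{p\to\infty}\overline\zeta_p/p=-d/2 .
\]
Moreover, let $\varepsilon\in(0,1)$, $p\ge p_0(\varepsilon)$, and $y\ne0$. Then
\[
 \E\left(|w(y)-w(0)|^p\right)\gtrsim\kappa^{-p(\frac d2-\varepsilon)/\xi}
 \qquad\text{for all small $\kappa$.}
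\]
Every limit point in law of $w$, as $\kappa\downarrow0$, is a mean-square continuous random field for which $\E(|w(y)-w(0)|^p)=\infty$.
\end{corollary}

The force plays no part in the mechanism. The same concentration occurs in free decay, from every nonzero initial state. We write $\nabla_yf:=f(\cdot+y)-f$.

\begin{theorem}\label{th:decay}
Let $f_0\in H\setminus\{0\}$ and $t,\varepsilon>0$. There exist $p_0<\infty$, constants $c,r_*>0$, and a neighborhood $\mathcal O$ of $f_0$ in $H$, such that
\[
 \E\int_{\R^d}\left|\nabla_y(G_r*U_tf)(x)\right|^p\d x\ge c^p\,r^{-p(\frac d2-\varepsilon)}
\]
whenever $f\in\mathcal O$, $p\ge p_0$, and $0<\kappa^{1/\xi}\le r\le r_*\wedge|y|$.
\end{theorem}

For a passive \emph{scalar} with bounded data, Theorem \ref{th:decay} is false by the maximum principle. The scalar exponents were computed perturbatively in \cite{CFKL,GK}. Instanton arguments \cite{BL,Ch} and simulations \cite{CLMV} suggest that they level off at a positive value. Thus the pressure changes the high-order statistics completely.

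The closest rigorous results concern other equations. For the Kraichnan scalar, see \cite{GGM,Ro} on anomalous regularization and dissipation, and \cite{BP} on regularity in $W^{s,p}$. The preprint \cite{AS} proves anomalous scaling, in a perturbative regime, for a scalar in a different self-similar random flow. Mean-square regularization for Kazantsev's magnetic model, which has no pressure, is proved in \cite{BGM}. Kumar \cite{Ku} and Kumar and Weber \cite{KW} study dissipation and mixing for \eqref{LPM} with deterministic velocities.

Our proof uses compactness and does not estimate $p_0$, so it leaves the following unanswered.

\begin{OP}
What is the critical order above which the zero-viscosity structure functions are infinite? Is $\overline\zeta_p<p(2-\xi)/2$ for every $p>2$?
\end{OP}

The argument runs as follows. In \S\ref{sec:Lie} we show that incompressible stirring can shrink a profile by any factor $M$, with almost no loss of energy. In \S\ref{sec:frame} we impose this stirring by a change of measure, whose price in $L^p(\P)$ tends to $1$ as $p\to\infty$. The errors made at one scale could cancel the profile at a later scale. To prevent this, we apply a fixed compact operator between successive stirrings. Its price does not depend on $M$, and this is the reason that \S\ref{sec:conc} reaches the exponent $d/2$.

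We close with some notation. The norm and inner product of $L^2$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. We put $V:=H\cap H^1$ and $H^\infty:=H\cap\bigcap_nH^n$. The set $\cS$ is dense in $H$ and in $V$. The Fourier transform is $\widehat f(k)=\int\e^{-ik\cdot x}f(x)\,\d x$, the multiplier with symbol $u$ is $u(D)$, and $\Pi$ is the Leray projection, whose symbol is $\Pi_k$. For a bounded divergence-free field $h$ and for $r>0$,
\[
 A_hf:=-\Pi[(h\cdot\nabla)f],\qquad (D_rf)(x):=r^{d/2}f(rx).
\]
The operator $A_h$ is skew-symmetric on $V$, and $D_r$ is orthogonal on $H$. We write $a\lesssim b$ when $a\le Cb$, with $C$ independent of the variables in which the bound is said to be uniform.

\section{Some Lie theory}\label{sec:Lie}

Let $h\in C_b^\infty$ be divergence free. Since $\Pi$ commutes with derivatives, $|\la A_hf,f\ra_{H^n}|\le C_n\|f\|_{H^n}^2$ on $H^\infty$. By the usual energy method, the closure of $A_h$ generates an orthogonal group $\e^{tA_h}$ that is also a $C_0$-group on every $H\cap H^n$. Hence $H^\infty$ is a core of $A_h$, and so is $\cS$.

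Let $\cG$ be the closure of the group generated by $\{\e^{A_h}:h\in\cS\}$, taken in the orthogonal group of $H$ with its strong topology. This section is devoted to the following deterministic fact.

\begin{theorem}\label{th:Lie}
The group $\cG$ contains $D_M$ for every $M>0$. Moreover, the linear span of $\cG f$ is dense in $H$ for every $f\in H\setminus\{0\}$.
\end{theorem}

We enlarge the set of available generators by taking brackets and limits, as is customary in geometric control theory \cite{AgS,JK}. Let $\fg$ be the set of skew-adjoint operators $X$ such that $\e^{tX}\in\cG$ for all $t\in\R$. The theorems of Lie--Trotter, Trotter--Kato, and Chernoff \cite[\S III.4--5]{EN} give the following three rules, respectively.
\begin{itemize}
\item[(L1)] The bounded elements of $\fg$ form a real vector space.
\item[(L2)] If $X_n\in\fg$, $X$ is skew-adjoint, and $X_nf\to Xf$ on a core of $X$, then $X\in\fg$.
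\item[(L3)] Suppose that each of $X,Y\in\fg$ is either a bounded Fourier multiplier or some $A_h$ with $h\in C^\infty_b$. If $[X,Y]$ extends from $H^\infty$ to a bounded operator, then $[X,Y]\in\fg$.
\end{itemize}
For (L3), put $\Phi(t):=\e^{\sqrt tX}\e^{\sqrt tY}\e^{-\sqrt tX}\e^{-\sqrt tY}\in\cG$. Taylor's formula gives $\Phi(t)f=f+t[X,Y]f+O(t^{3/2})$ for $f\in H^\infty$. Chernoff's theorem then gives $\Phi(t/n)^n\to\e^{t[X,Y]}$ strongly.

By (L2), if $A_{h_n}\in\fg$ and $h_n\to h\in C_b^\infty$ boundedly and pointwise, then $A_h\in\fg$. This applies to the shear flows
\begin{equation}\label{shear}
 h^{\rm c}(x)=\cos(q\cdot x)v,\qquad h^{\rm s}(x)=\sin(q\cdot x)v\qquad(q\ne0,\ v\perp q).
\end{equation}
Indeed, for either of them take $h_n=\Pi[\chi(\cdot/n)h]$, where $\chi$ is real, $\widehat\chi\in C_c^\infty$ and $\chi(0)=1$. Then $h_n\in\cS$ for large $n$. Letting $q\to0$ in $h^{\rm c}$ shows that $\cG$ contains the translations.

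The two flows in \eqref{shear} commute. Because of the pressure, the corresponding operators do not. Their commutator is a curvature operator of the group of volume-preserving maps, in the sense of Arnold \cite{Arn}. We use it to produce new elements of $\fg$.

\begin{lemma}\label{lem:mult}
For every real $\Psi\in C_c^\infty(0,\infty)$ and $1\le\alpha\le d$, the multiplier with symbol $i\Psi(|k|)k_\alpha$ belongs to $\fg$.
\end{lemma}

\begin{proof}
On the complexification of $H$, put $L_{\pm q}f:=-\Pi[\e^{\pm iq\cdot x}(v\cdot\nabla)f]$. Then $[A_{h^{\rm c}},A_{h^{\rm s}}]=\frac i2[L_q,L_{-q}]$. Since $v\perp q$, the operator $L_{\pm q}L_{\mp q}$ is the multiplier with symbol
\[
 -(v\cdot k)^2\,\Pi_k\Pi_{k\mp q}\Pi_k
 =-(v\cdot k)^2\left(\Pi_k-\frac{\Pi_kq\otimes\Pi_kq}{|k\mp q|^2}\right).
\]
The commutator is bounded, because $|v\cdot k|\le|v|\,|k\mp q|$. Sum over an orthonormal basis of vectors $v\in q^\perp$. By (L1) and (L3), $i\Lambda_q(D)\in\fg$, where
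\[
 \Lambda_q(k):=|\Pi_qk|^2\left(\frac1{|k-q|^2}-\frac1{|k+q|^2}\right)\Pi_kq\otimes\Pi_kq .
\]
Note that $|\Lambda_q(k)|\le|q|^2$ and $\Lambda_{\varrho q}(k)=\varrho^2\Lambda_q(k/\varrho)$ for $\varrho>0$.

We claim that, for every $a\in\R^d$,
\begin{equation}\label{avg}
 \int_{|\omega|=1}(a\cdot\omega)\Lambda_\omega(k)\,\d\omega=\psi(|k|)\,\frac{a\cdot k}{|k|}\,\Pi_k .
\end{equation}
The map that fixes $k$ and equals $-I$ on $k^\perp$, applied to $\omega$, leaves $\Lambda_\omega(k)$ unchanged. Hence the integral vanishes when $a\perp k$. When $a$ is parallel to $k$, the integral commutes with all orthogonal maps of $k^\perp$, so it is a multiple of $\Pi_k$. Taking traces gives \eqref{avg} with
\[
 \psi(s)=\frac{4s^3}{d-1}\int_{|\omega|=1}
 \frac{\omega_1^2(1-\omega_1^2)^2}{|se_1-\omega|^2\,|se_1+\omega|^2}\,\d\omega,
 \qquad 0<\psi(s)\lesssim s^3\wedge s^{-1}.
\]
The Riemann sums for \eqref{avg} converge boundedly for a.e.\ $k$. Therefore the multiplier $i\psi(|k|/\varrho)k_\alpha/|k|$ is in $\fg$ for every $\varrho>0$.

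The function $u\mapsto\psi(\e^u)$ is nonzero and decays exponentially. Its Fourier transform is thus analytic, and is nonzero almost everywhere. By Wiener's $L^2$ theorem, its translates span a dense subspace of $L^2(\R)$. Consequently, some sequence of real linear combinations of the functions $\psi(s/\varrho)$ converges to $s\Psi(s)$ for a.e.\ $s$. The corresponding orthogonal groups converge strongly, by dominated convergence. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Lie}]
Let $\eta$ be a smooth radial probability density supported in $\{1\le|q|\le2\}$, and put $\eta_\delta:=\delta^{-d}\eta(\cdot/\delta)$. Choose $\Psi\in C_c^\infty(0,\infty)$ equal to $\log$ on $[\delta,1/\delta]$. Let $Y_\alpha$ be the multiplier of Lemma \ref{lem:mult}, and put
\[
 h_\alpha(x):=\int\e^{iq\cdot x}\,\Pi_qe_\alpha\,\eta_\delta(q)\,\d q .
\]
Then $h_\alpha\in\cS$ and $\widehat{A_{h_\alpha}f}(k)=-i\int(\Pi_qk)_\alpha\Pi_k\widehat f(k-q)\eta_\delta(q)\,\d q$. Since $\Pi_qk\cdot k=\Pi_qk\cdot(k-q)=|\Pi_qk|^2$, the operator $X_\delta:=\sum_\alpha[Y_\alpha,A_{h_\alpha}]$ satisfies
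\[
 \widehat{X_\delta f}(k)=\int|\Pi_qk|^2\left\{\Psi(|k|)-\Psi(|k-q|)\right\}\Pi_k\widehat f(k-q)\,\eta_\delta(q)\,\d q .
\]
Each commutator is bounded, because $\Psi$ and $\eta_\delta$ have compact support. Hence $X_\delta\in\fg$.

Fix $f\in\cS$. For small $\delta$ we may replace $\Psi$ by $\log$ in the last integral. If $\vartheta$ is the angle between $q$ and $k$, then $|\Pi_qk|^2=|k|^2\sin^2\vartheta$ and
\[
 \log|k|-\log|k-q|=\frac{q\cdot k}{|k|^2}-\frac{|q|^2(1-2\cos^2\vartheta)}{2|k|^2}+O(|q|^3).
\]
Expand $\widehat f(k-q)$ as well. The term of first order in $q$ is odd and integrates to zero. The spherical average of $\sin^2\vartheta\cos^2\vartheta$ is $c_d:=(d-1)/(d(d+2))$, and that of $\sin^2\vartheta\,(1-2\cos^2\vartheta)$ is $dc_d$. Also, $(k\cdot\nabla)\widehat f(k)$ is orthogonal to $k$. It follows that
\[
 \delta^{-2}\widehat{X_\delta f}\longrightarrow
 -c_d\left(\int|q|^2\eta(q)\,\d q\right)\left(k\cdot\nabla+\frac d2\right)\widehat f
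 \qquad\text{in $L^2$, as $\delta\downarrow0$}.
\]
In Fourier variables, $-(k\cdot\nabla+d/2)$ is the generator of $t\mapsto D_{\exp t}$. The set $\cS$ is a core of this generator, since it is dense and invariant. Thus (L2) gives $D_M\in\cG$.

For the second assertion, let $N$ be the orthogonal projection onto a closed $\cG$-invariant subspace. Then $N$ commutes with $\cG$. Since it commutes with translations, it is a multiplier, and its symbol $N(k)$ is a projection of the complexified space $k^\perp$. It also commutes with every $L_q$. By Fubini's theorem,
\begin{equation}\label{inter}
 N(l)\Pi_l\Pi_k=\Pi_l\Pi_kN(k)\qquad\text{for a.e.\ $(k,l)$}.
\end{equation}
Use this for both $(k,l)$ and $(l,k)$. We find that $N(k)$ commutes with $\Pi_k\Pi_l\Pi_k$, and hence with $\Pi_kl\otimes\Pi_kl$, for a.e.\ $l$. So $N(k)$ is a scalar on $k^\perp$. By \eqref{inter} this scalar is a.e.\ constant, and therefore $N$ is $0$ or $I$.
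\end{proof}

\section{Preliminary estimates}\label{sec:prelim}

\subsection{The solution operator}

In order to rescale, we allow the covariance $C_m$ for any $m>0$, and write $\theta:=(m,\kappa)$. The reproducing kernel space $\cH_m$ of $C_m$ consists of the divergence-free fields with
\[
 \|h\|_{\cH_m}^2:=(2\pi)^{-2d}\int\frac{|\widehat h(q)|^2}{\mu_m(q)}\,\d q<\infty .
\]
This norm is translation invariant and increases with $m$. We have $W=\sum_j\sigma_jB_j$, where $(\sigma_j)$ is an orthonormal basis of $\cH_m$ and the $B_j$ are independent Brownian motions. The It\^o form of the unforced equation is
\begin{equation}\label{Ito}
 \d\la w,\phi\ra=-\Big\{\kappa\la\nabla w,\nabla\phi\ra+\frac12\sum_j\la A_{\sigma_j}w,A_{\sigma_j}\phi\ra\Big\}\d t
 +\sum_j\la A_{\sigma_j}w,\phi\ra\,\d B_j\qquad(\phi\in V).
\end{equation}
Since $\sum_j\|A_{\sigma_j}f\|^2\le C(m)\|\nabla f\|^2$ and $\kappa>0$, this is a coercive linear equation. By \cite{KR}, for each $w(0)=f\in H$ it has a unique adapted solution with paths in $C(\R_+;H)\cap L^2_{\rm loc}(\R_+;V)$, and It\^o's formula holds for the squared norm. Skew-symmetry then gives
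\begin{equation}\label{energy}
 \|w(t)\|^2+2\kappa\int_0^t\|\nabla w(s)\|^2\,\d s=\|f\|^2\qquad\text{a.s.}
\end{equation}
Thus the solution operators $U_{s,t}=U^\theta_{s,t}$ are random contractions. They are independent over disjoint time intervals, and $U_{s,t}=U_{u,t}U_{s,u}$ a.s.\ for $s\le u\le t$. We use three symmetries.

\emph{Translation.} $U_t[f(\cdot+z)]$ has the same law as $(U_tf)(\cdot+z)$.

\emph{Scaling.} Since $r^{-\xi}C_m(rx)=C_{mr}(x)$,
\begin{equation}\label{scaling}
 D_rU^{(m,\kappa)}_{r^{2-\xi}t}f\quad\text{has the same law as}\quad U_t^{(mr,\kappa r^{-\xi})}D_rf .
\end{equation}

\emph{Time reversal.} $U_{-s,0}^*=U'_{0,s}$ a.s., where $U'$ is driven by $B_j'(u):=B_j(-u)-B_j(0)$. To see this, project \eqref{Ito} onto a finite-dimensional subspace of $V$. The drift matrix is symmetric and the noise matrices are skew, so the identity follows by transposing the Euler products. It passes to the weak $L^2$ limit of these Galerkin approximations.

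Next, with $\vartheta$ the angle between $k$ and $l$, define
\[
 J_m(k,l):=\mu_m(l-k)\,|\Pi_{l-k}k|^2\left(1-\frac{\sin^2\vartheta}{d-1}\right).
\]
This kernel is rotation invariant. It is symmetric because $\Pi_{l-k}k=\Pi_{l-k}l$. If $u$ is a bounded radial function and $f\in V$, then \eqref{cov} gives
\begin{equation}\label{J}\begin{split}
 (2\pi)^d\sum_j\la A_{\sigma_j}f,u(D)A_{\sigma_j}f\ra
 &=\iint\mu_m(l-k)|\Pi_{l-k}k|^2|\Pi_l\widehat f(k)|^2u(l)\,\d l\,\d k\\
 &=\iint J_m(k,l)u(l)|\widehat f(k)|^2\,\d l\,\d k .
\end{split}\end{equation}
For the second line we averaged $l$ over the orthogonal maps that fix $k$. Take $u\equiv1$, and take expectations in \eqref{Ito}. For $m=1$ this shows that $Q_t^\kappa:=\E U_t$ is the multiplier with symbol
\begin{equation}\label{Q}
 \exp\left(-t\kappa|k|^2-\frac t2\int J_1(k,l)\,\d l\right).
\end{equation}
We use this formula for $\kappa=0$ too. The operators $Q_t^\kappa$ are injective, and they are strongly continuous in $(t,\kappa)\in\R_+^2$.

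\subsection{Moments of the stationary solution}

Now $m=1$. Given $W$, the variance of \eqref{stat} is
\[
 \Gamma(\phi):=\sum_i\int_{-\infty}^0\d s\int_{\R^d}\d z\ \la U_{s,0}[\rho_i(\cdot-z)],\phi\ra^2 .
\]
Consequently, $\E(|\la w,\phi\ra|^p)=c_p\,\E[\Gamma(\phi)^{p/2}]$, where $c_p$ is the $p$th absolute moment of a standard normal law.

\begin{proposition}\label{pr:upper}
Let $0<\gamma<d+2-\xi$ and $p\ge2$. Uniformly for $\kappa>0$ and $\phi\in L^2$,
\begin{equation}\label{upper}
 \E\left(\la w,\phi\ra^2\right)\lesssim\int\left(1\wedge|k|^{-\gamma}\right)|\widehat\phi(k)|^2\,\d k
 \qquad\text{and}\qquad
 \E\left(|\la w,\phi\ra|^p\right)\lesssim\|\phi\|^p .
\end{equation}
\end{proposition}

The proof needs a supersolution for the operator $\cL u(k):=\int J_1(k,l)\{u(l)-u(k)\}\,\d l$. We find one by an inversion, known in wave turbulence as Zakharov's transformation.

\begin{lemma}\label{lem:super}
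Let $0<\gamma<d+2-\xi$, and let $\mathcal A\subset\R^d\setminus\{0\}$ be compact. If $R$ is large, then $u(k):=R^{-\gamma}\wedge|k|^{-\gamma}$ satisfies $\cL u\le-c\,\mathbf 1_{\mathcal A}$ for some $c>0$.
\end{lemma}

\begin{proof}
Put $u_0(k):=|k|^{-\gamma}$ and $e:=e_1$. By scaling,
\[
 \cL u_0(k)=|k|^{2-\xi-\gamma}\,\mathcal I(1/|k|),\qquad
 \mathcal I(m):=\int J_m(e,l)\left(|l|^{-\gamma}-1\right)\d l .
\]
The integrand is $O(|l|^{2-\gamma})$ near $0$ and $O(|l|^{-d-\xi})$ near infinity. Near $e$, the sum of its values at $e+q$ and $e-q$ is $O(|q|^{2-d-\xi})$. These bounds are uniform in $m$. Hence, as $m\downarrow0$, $\mathcal I(m)$ tends to the principal value $\mathcal I(0)$.

In the principal value we may remove the set $\{|l-e|\le\delta|l|^{1/2}\}$ in place of the ball $\{|l-e|\le\delta\}$. Indeed, the two differ by a set of volume $O(\delta^{d+1})$, on which the integrand is $O(\delta^{1-d-\xi})$. The first set is invariant under $l\mapsto l/|l|^2$. By symmetry and homogeneity, $J_0(e,l/|l|^2)=|l|^{d+\xi-2}J_0(e,l)$. Inverting the region $|l|<1$ therefore gives
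\[
 \mathcal I(0)=\int_{|l|>1}J_0(e,l)\left(|l|^{-\gamma}-1\right)\left(1-|l|^{\gamma-(d+2-\xi)}\right)\d l<0 .
\]

Choose $R$ so that $\mathcal A\subset\{|k|<R\}$ and $\cL u_0\le0$ on $\{|k|\ge R\}$. For $|k|\ge R$ we have $\cL u(k)\le\cL u_0(k)\le0$. For $0<|k|<R$,
\[
 \cL u(k)=-\int_{|l|>R}J_1(k,l)\left(R^{-\gamma}-|l|^{-\gamma}\right)\d l ,
\]
which is continuous and strictly negative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
We may replace $\phi$ by $\Pi\phi$. Let $\mathcal A$ be the union of the supports of the $\widehat\rho_i$, and put $\mathfrak a(f):=\int_{\mathcal A}|\widehat f|^2$. By time reversal and Plancherel's theorem,
\[
 \Gamma(\phi)\lesssim\int_0^\infty\mathfrak a(U'_{0,s}\phi)\,\d s .
\]
Apply It\^o's formula to $\|\sqrt u(D)U_t\phi\|^2$, with $u$ from Lemma \ref{lem:super}. By \eqref{J}, after we drop the viscous term,
\[
 0\le\int u\,|\widehat\phi|^2\,\d k+\E\int_0^t\d s\int(\cL u)\,|\widehat{U_s\phi}|^2\,\d k .
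\]
Hence $\E\int_0^\infty\mathfrak a(U_s\phi)\,\d s\le c^{-1}\int u|\widehat\phi|^2\le C\|\phi\|^2$. This proves the first bound.

By the Markov property and \eqref{energy}, the conditional expectation of $\int_t^\infty\mathfrak a(U_s\phi)\,\d s$, given the noise up to time $t$, is also at most $C\|\phi\|^2$. Expand the $n$th power of the integral over ordered times and condition $n$ times. This gives
\[
 \E\left[\left(\int_0^\infty\mathfrak a(U_s\phi)\,\d s\right)^n\right]\le n!\,C^n\|\phi\|^{2n},
\]
and the second bound follows.
\end{proof}

With $\gamma>d$, the first bound in \eqref{upper} shows that $w(x)=\lim_{r\downarrow0}w_r(x)$ exists in $L^2(\P)$. It defines a homogeneous, mean-square continuous field. By Jensen's inequality,
\begin{equation}\label{Jensen}
 S_p^\kappa(r,y)\le S_p^\kappa(0,y).
\end{equation}

\section{A moving frame}\label{sec:frame}

Let $p\ge2$, $\tau>0$, and let $T$ be a bounded, non random operator on $H$. Its \emph{cost} $[T]_{\theta,\tau}$ is the least $a\in[0,\infty]$ such that
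\[
 N(Tf)\le a\left\{\E\left[N(U^\theta_\tau f)^p\right]\right\}^{1/p}
\]
for all $f\in H$ and all continuous, translation-invariant seminorms $N$ on $H$. We suppress $p$ in the notation. The cost is subadditive and absolutely homogeneous in $T$. Furthermore,
\begin{equation}\label{rules}\begin{gathered}
 {}[T_2T_1]_{\theta,\tau_1+\tau_2}\le[T_2]_{\theta,\tau_2}[T_1]_{\theta,\tau_1},\qquad
 [Q_\tau^\kappa]_{(1,\kappa),\tau}\le1,\\
 {}[D_r^{-1}TD_r]_{(1,\kappa),\,r^{2-\xi}\tau}=[T]_{(r,\kappa r^{-\xi}),\,\tau}.
\end{gathered}\end{equation}
For the first rule, note that $f\mapsto\{\E[N(U_{\tau_2}f)^p]\}^{1/p}$ is again a continuous, translation-invariant seminorm, and use the Markov property. The second is Jensen's inequality, and the third follows from \eqref{scaling}.

We construct two kinds of operators whose cost stays bounded as $\theta\to(0,0)$.

\begin{proposition}\label{pr:F}
Let $R\in\cG$, let $\mathcal K\subset H$ be compact, and let $\eta>0$. For every sufficiently small $\tau>0$ there exist $I<\infty$ and contractions $F^\theta$, for $\theta\in(0,1]^2$, such that
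\[
 \sup_{f\in\mathcal K}\|F^\theta f-Rf\|\le\eta
 \qquad\text{and}\qquad[F^\theta]_{\theta,\tau}\le\e^{I/(p-1)}
\]
for all $\theta\in(0,1]^2$ and $p\ge2$.
\end{proposition}

\begin{proposition}\label{pr:K}
There exist $\delta,a\in(0,\infty)$, operators $K^\theta$ for $\theta\in(0,1]^2$, and a nonzero, compact, skew-symmetric operator $K$, such that $[K^\theta]_{\theta,3\delta}\le a$ for all $\theta\in(0,1]^2$ and $p\ge2$, and
\[
 \|K^\theta-K\|\to0\qquad\text{as $\theta\to(0,0)$}.
\]
\end{proposition}

As $m\downarrow0$, the variance of the velocity diverges, but that of its increments does not. We therefore follow a point that moves with the locally averaged velocity. This is a version of the quasi-Lagrangian frame of Belinicher and L'vov \cite{BeL}.

Fix a real radial function $\chi$ such that $\widehat\chi\in C_c^\infty(\{|q|<1\})$ and $\widehat\chi(0)=1$. For a field $h$ put $\bar h:=(\chi*h)(0)\in\R^d$. Define a symmetric form on $V$ by
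\[
 \cE_\theta(f,g):=\kappa\la\nabla f,\nabla g\ra+\frac12\sum_j\la A_{\sigma_j-\bar\sigma_j}f,A_{\sigma_j-\bar\sigma_j}g\ra,
\]
and write $\cE_\theta(f):=\cE_\theta(f,f)$. By \eqref{cov} and Parseval's identity,
\begin{equation}\label{form}
 \cE_\theta(f)=\kappa\|\nabla f\|^2+\frac12\sum_{\alpha=1}^d\int
 \left\|\Pi\left[(\e^{iq\cdot x}-\widehat\chi(q))(\Pi_qe_\alpha\cdot\nabla)f\right]\right\|^2\mu_m(q)\,\d q .
\end{equation}
In particular, $\cE_\theta$ does not depend on the choice of $(\sigma_j)$. It increases as $m$ decreases, and for each $m>0$ it is bounded on $V$.

\begin{lemma}\label{lem:form}
Uniformly for $m\in(0,1]$, $\kappa\in[0,1]$, and $f\in V$,
\[
 \|\nabla f\|^2\lesssim\cE_\theta(f)\lesssim\int(1+|x|^2)|\nabla f(x)|^2\,\d x .
\]
\end{lemma}

\begin{proof}
We have $|\e^{iq\cdot x}-\widehat\chi(q)|\lesssim(1\wedge|q|)(1+|x|)$ and $\int(1\wedge|q|^2)\mu_0(q)\,\d q<\infty$. This gives the upper bound.

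For the lower bound, keep only the shell $1\le|q|\le2$ in \eqref{form}. There $\widehat\chi=0$ and $\mu_m\gtrsim1$, so
\[
 \cE_\theta(f)\gtrsim\int\d k\int_{1\le|q|\le2}\d q\ |\Pi_qk|^2\,|\Pi_{k+q}\widehat f(k)|^2 .
\]
Let $v\perp k$ be the real or the imaginary part of $\widehat f(k)$. If $q\cdot k\ge0$, then $|k+q|\ge|q|$, and hence
\[
 |\Pi_{k+q}v|^2=|v|^2-\frac{(q\cdot v)^2}{|k+q|^2}\ge|\Pi_qv|^2 .
\]
By rotation invariance, the integral of $|\Pi_qk|^2|\Pi_qv|^2$ over this half of the shell is a fixed positive multiple of $|k|^2|v|^2$.
\end{proof}

Thus $\cE_\theta$ is closed on $V$. For $h\in\cS$, let $P_t^{\theta,h}$ be the contraction semigroup of the form $\cE_\theta(f,g)-\la A_hf,g\ra$, and put $P_t^\theta:=P_t^{\theta,0}$.

\begin{lemma}\label{lem:cost}
Let $\theta\in(0,1]^2$, $h\in\cS$, and $t,\delta>0$. Then
\begin{equation}\label{cost1}
 [P_t^{\theta,h}]_{\theta,t}\le\exp\left(\frac{t\|h\|_{\cH_1}^2}{2(p-1)}\right).
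\end{equation}
If $\bar h=0$, then also
\begin{equation}\label{cost2}
 \left[\int_\delta^{2\delta}P^\theta_{3\delta-s}A_hP^\theta_s\,\d s\right]_{\theta,3\delta}\le\sqrt\delta\,\|h\|_{\cH_1}.
\end{equation}
\end{lemma}

\begin{proof}
For $c\in\R^d$, let $X$ solve the It\^o equation
\[
 \d X=\sum_j(\chi*\sigma_j)(X)\,\d B_j+c\,\d t,\qquad X_0=0 .
\]
Its coefficient is Lipschitz as a map into $\ell^2$, because $\widehat\chi$ has compact support. Put
\[
 \tilde w(t):=(U_tf)(X_t+\cdot),\qquad\tilde\sigma_j:=\sigma_j(X_t+\cdot),\qquad b_j:=(\chi*\sigma_j)(X_t).
\]
At every time, $(\tilde\sigma_j)$ is an orthonormal basis of $\cH_m$, and $b_j=(\chi*\tilde\sigma_j)(0)$.

Let $\phi\in\cS$. It\^o's product rule for $\la\tilde w,\phi\ra=\la U_tf,\phi(\cdot-X_t)\ra$ gives the martingale part $\sum_j\la A_{\tilde\sigma_j-b_j}\tilde w,\phi\ra\,\d B_j$ and the drift
\[
 -\kappa\la\nabla\tilde w,\nabla\phi\ra-\la A_c\tilde w,\phi\ra
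 -\frac12\sum_j\Big\{\la A_{\tilde\sigma_j}\tilde w,A_{\tilde\sigma_j}\phi\ra
 -2\la A_{\tilde\sigma_j}\tilde w,A_{b_j}\phi\ra+\la A_{b_j}\tilde w,A_{b_j}\phi\ra\Big\}.
\]
The projection can be dropped from the cross term, since $(b_j\cdot\nabla)\phi$ is divergence free. Also, $\sum_j\tilde\sigma_j(x)\otimes b_j=(\chi*C_m)(x)$ is a symmetric matrix. Hence
\[
 \sum_j\la A_{\tilde\sigma_j}\tilde w,A_{b_j}\phi\ra
 =\sum_{\alpha,\alpha'}\int(\chi*C_m)_{\alpha\alpha'}\,\partial_\alpha\tilde w\cdot\partial_{\alpha'}\phi\,\d x
 =\sum_j\la A_{b_j}\tilde w,A_{\tilde\sigma_j}\phi\ra .
\]
We conclude that
\begin{equation}\label{frame}
 \d\la\tilde w,\phi\ra=-\left\{\cE_\theta(\tilde w,\phi)+\la A_c\tilde w,\phi\ra\right\}\d t
 +\sum_j\la A_{\tilde\sigma_j-b_j}\tilde w,\phi\ra\,\d B_j .
\end{equation}

Consider the martingale $Y_t:=\sum_j\int_0^t\la h,\tilde\sigma_j\ra_{\cH_m}\d B_j$. Its quadratic variation is $t\|h\|^2_{\cH_m}$. Its covariation with \eqref{frame} is $\la A_{h-\bar h}\tilde w,\phi\ra\,\d t$.

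Choose $c=-\bar h$, and put $Z_t:=\exp(Y_t-\frac t2\|h\|_{\cH_m}^2)$ and $z(t):=\E[Z_t\tilde w(t)]$. By \eqref{energy}, $z\in L^2_{\rm loc}(\R_+;V)$. For the same reason, the local martingale part of $Z\la\tilde w,\phi\ra$ is dominated on bounded intervals by a multiple of $\sup Z$, so it is a martingale. Therefore
\[
 \frac{\d}{\d t}\la z,\phi\ra=-\cE_\theta(z,\phi)+\la A_hz,\phi\ra,\qquad z(0)=f .
\]
Uniqueness for this deterministic equation gives $z(t)=P_t^{\theta,h}f$. If $N$ is a continuous, translation-invariant seminorm and $p':=p/(p-1)$, then
\[
 N(P_t^{\theta,h}f)\le\E[Z_tN(U_tf)]\le\{\E Z_t^{p'}\}^{1/p'}\left\{\E\left[N(U_tf)^p\right]\right\}^{1/p}.
\]
The first factor equals $\exp\{\frac12(p'-1)t\|h\|_{\cH_m}^2\}$. This proves \eqref{cost1}.

Now suppose that $\bar h=0$, and take $c=0$. Then $\E\tilde w(t)=P_t^\theta f$. Put $z(t):=\E[(Y_{t\wedge2\delta}-Y_{t\wedge\delta})\tilde w(t)]$. The same argument gives
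\[
 \frac{\d}{\d t}\la z,\phi\ra=-\cE_\theta(z,\phi)+\mathbf 1_{[\delta,2\delta]}(t)\la A_hP_t^\theta f,\phi\ra,\qquad z(0)=0 .
\]
By Duhamel's formula, $z(3\delta)$ is the operator in \eqref{cost2} applied to $f$. Since $p'\le2$, the $L^{p'}(\P)$ norm of $Y_{2\delta}-Y_\delta$ is at most $\sqrt\delta\|h\|_{\cH_1}$. H\"older's inequality gives \eqref{cost2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:F}]
Fix $h\in\cS$. The operator $P_s^{\theta,h/s}$ is the time-one map of the semigroup of the form $s\cE_\theta(f,g)-\la A_hf,g\ra$. Let $\mathcal R$ be the resolvent of that semigroup at $1$. For $f\in\cS$, the field $z:=\mathcal R(f-A_hf)-f$ satisfies
\[
 \|z\|^2+s\cE_\theta(z)=-s\cE_\theta(f,z)\le\frac s4\cE_\theta(f)+s\cE_\theta(z).
\]
By Lemma \ref{lem:form}, $z\to0$ as $s\downarrow0$, uniformly in $\theta$. The set $(1-A_h)\cS$ is dense, because $\cS$ is a core. Hence $\mathcal R\to(1-A_h)^{-1}$ strongly along every sequence $(s_n,\theta_n)$ with $s_n\to0$. By the Trotter--Kato theorem,
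\[
 P_s^{\theta,h/s}\to\e^{A_h}\qquad\text{strongly as $s\downarrow0$, uniformly for $\theta\in(0,1]^2$.}
\]

Strong convergence of contractions is preserved by products, and it is uniform on compact sets. Choose $h_1,\dots,h_n\in\cS$ such that $\e^{A_{h_n}}\cdots\e^{A_{h_1}}$ is within $\eta/2$ of $R$ on $\mathcal K$. With $s:=\tau/n$, put
\[
 F^\theta:=P_s^{\theta,h_n/s}\cdots P_s^{\theta,h_1/s}.
\]
For small $\tau$ this is within $\eta$ of $R$ on $\mathcal K$. By \eqref{rules} and \eqref{cost1}, the bound on its cost holds with $I=(2s)^{-1}\sum_i\|h_i\|_{\cH_1}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:K}]
We use the monotone convergence theorem for forms \cite[Theorem 3.1]{Si}: if closed nonnegative forms increase, and their supremum is finite on a dense set, then the supremum is a closed form and the resolvents converge strongly. By Lemma \ref{lem:form} this applies to $\cE_{(m,0)}$ as $m\downarrow0$. The limit form is finite on $\cS$ and dominates a multiple of $\|\nabla f\|^2$. Let $P_t^0$ be its semigroup.

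Lemma \ref{lem:form} also gives $\cE_{(m,0)}\le\cE_{(m,\kappa)}\le(1+C\kappa)\cE_{(m,0)}$. The resolvents at $1$ of $\cE_{(m,0)}$ and $\cE_{(m,\kappa)}$ therefore differ by at most $C\kappa$ in norm. Hence $P_t^\theta\to P_t^0$ strongly as $\theta\to0$. All of these semigroups are self-adjoint, and the spectral theorem gives
\begin{equation}\label{smooth}
 \|\nabla P_t^\theta f\|\lesssim t^{-1/2}\|f\|\qquad\text{uniformly for $\theta\in(0,1]^2\cup\{0\}$ and $t>0$.}
\end{equation}

Fix a nonzero $h\in\cS$ such that $\widehat h$ vanishes on the unit ball. Then $\bar h=0$. Put
\[
 K^\theta:=\int_\delta^{2\delta}P^\theta_{3\delta-s}A_hP^\theta_s\,\d s,\qquad K:=K^0,\qquad a:=\sqrt\delta\,\|h\|_{\cH_1}.
\]
The bound on the cost is \eqref{cost2}. The substitution $s\mapsto3\delta-s$ shows that $K^*=-K$.

The Fourier kernel of $A_h$ is a nonzero constant multiple of $(\widehat h(k-l)\cdot l)\,\Pi_k\Pi_l$. Thus $\la A_hf,g\ra\ne0$ for some $f,g\in\cS$. As $s\downarrow0$, $P_s^0f\to f$ in the form norm, and hence in $V$. It follows that $\delta^{-1}\la Kf,g\ra\to\la A_hf,g\ra$ as $\delta\downarrow0$. Fix $\delta$ so small that $K\ne0$.

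Finally, let $\theta_n\to0$, where $\theta_n=0$ is allowed, and let $f_n\to f$ and $g_n\to g$ weakly in $H$. Fix $s\in[\delta,2\delta]$. Self-adjointness, strong convergence, and \eqref{smooth} imply that
\[
 P_s^{\theta_n}f_n\to P_s^0f\quad\text{and}\quad P_{3\delta-s}^{\theta_n}g_n\to P^0_{3\delta-s}g\qquad\text{weakly in $V$}.
\]
Multiplication by $h$ is compact from $H^1$ to $L^2$. Therefore $\la A_hu,v\ra=-\int(h\cdot\nabla)u\cdot v$ converges along these two sequences. By \eqref{smooth} and dominated convergence,
\[
 \la K^{\theta_n}f_n,g_n\ra\to\la Kf,g\ra .
\]
The case $\theta_n\equiv0$ says that $K$ is compact. Subtracting that case from the general one gives $\la(K^{\theta_n}-K)f_n,g_n\ra\to0$. Since the unit ball of $H$ is weakly sequentially compact, $\|K^\theta-K\|\to0$.
\end{proof}

\section{Concentration of energy}\label{sec:conc}

We return to $m=1$. By \eqref{energy}, $\|G_r*U_tf\|_\infty\lesssim r^{-d/2}\|f\|$ almost surely. The next result says that the high moments come close to this bound.

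\begin{proposition}\label{pr:conc}
Let $f_0\in H\setminus\{0\}$ and $t,\varepsilon>0$. There exist $p_0<\infty$, constants $c,r_*>0$, and a neighborhood $\mathcal O$ of $f_0$, such that
\[
 \left\{\E\left(\|G_r*U_tf\|_\infty^p\right)\right\}^{1/p}\ge c\,r^{-\frac d2+\varepsilon}
\]
whenever $f\in\mathcal O$, $p\ge p_0$, and $0<\kappa^{1/\xi}\le r\le r_*$.
\end{proposition}

\begin{proof}
Take $K$, $K^\theta$, $\delta$, and $a$ from Proposition \ref{pr:K}. There are four steps.\\

\noindent\textbf{Step 1. An invariant cone.}
Let $\lambda:=\|K\|>0$, and let $\Xi$ be the orthogonal projection onto $H_0:=\ker(K^*K-\lambda^2)$. Since $K$ is compact and skew, $H_0$ is nonzero and finite dimensional, and $K$ commutes with $\Xi$. We have $\|Kf\|=\lambda\|f\|$ on $H_0$, while the norm of $K$ on $H_0^\perp$ is some $\lambda'<\lambda$.

The norm $N_0(f):=\|G_1*f\|_\infty$ is continuous on $H$, and it is equivalent to $\|\cdot\|$ on $H_0$. Hence we can choose $b\in(0,1)$ and $c_0>0$ such that
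\begin{equation}\label{N0}
 N_0(f)\ge c_0\|\Xi f\|\qquad\text{on the open cone }\cC:=\{f:\|f-\Xi f\|<b\|\Xi f\|\}.
\end{equation}
If $\|T-K\|\le\eta$ and $f\in\cC$, then
\[
 \|\Xi Tf\|\ge(\lambda-2\eta)\|\Xi f\|,\qquad\|(I-\Xi)Tf\|\le(\lambda'b+2\eta)\|\Xi f\| .
\]
Fix $\eta\in(0,\lambda/4)$ so that $\lambda'b+2\eta<b(\lambda-2\eta)$. Then
\begin{equation}\label{cone}
 \|T-K\|\le\eta,\ f\in\cC\quad\Longrightarrow\quad Tf\in\cC\ \text{ and }\ \|\Xi Tf\|\ge\tfrac\lambda2\|\Xi f\| .
\end{equation}

\noindent\textbf{Step 2. Passing from one scale to the next.}
Choose $M>1$ such that
\begin{equation}\label{M}
 M^{-\varepsilon}\le\lambda/(4a).
\end{equation}
By Theorem \ref{th:Lie}, $D_M\in\cG$. Apply Proposition \ref{pr:F} to $R=D_M$ with tolerance $\eta/2$, taking for $\mathcal K$ the closure of the image of the unit ball under $K$. We obtain a time $\tau'$, a constant $I$, and contractions $F^\theta$. Put
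\[
 T^\theta:=F^\theta K^\theta,\qquad\tau:=3\delta+\tau',\qquad p_0:=2+I/\log2 .
\]
Choose $m_0\in(0,1)$ so that $\|K^\theta-K\|\le\eta/2$ on $(0,m_0]^2$. Since $T^\theta-D_MK=F^\theta(K^\theta-K)+(F^\theta-D_M)K$,
\begin{equation}\label{step}
 \|D_M^{-1}T^\theta-K\|\le\eta\quad\text{and}\quad[T^\theta]_{\theta,\tau}\le2a
 \qquad\text{for $\theta\in(0,m_0]^2$ and $p\ge p_0$}.
\end{equation}
Put $r_j:=r_0M^{-j}$ and $t_n:=\tau\sum_{0\le j<n}r_j^{2-\xi}$. Because $\xi<2$, we can fix $r_0\in(0,m_0]$ so that $t_\infty\le t/2$.\\

\noindent\textbf{Step 3. Entering the cone.}
By \eqref{Q}, $f_*:=Q^0_{t-t_\infty}f_0$ is nonzero. By Theorem \ref{th:Lie} there is a finite sum $R_*=\sum_ic_iR_i$, with $R_i\in\cG$ and $c_i\in\R$, such that $D_{r_0}R_*f_*\in\cC$. Put $L:=\sum_i|c_i|$. Choose $\eta_*,c_*>0$ so that the closed ball of radius $2L\eta_*$ about $D_{r_0}R_*f_*$ lies in $\{z\in\cC:\|\Xi z\|\ge c_*\}$.

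Apply Proposition \ref{pr:F} to each $R_i$, with $\mathcal K=\{f_*\}$, tolerance $\eta_*$, and a common time $\tau_*<t/4$. We take $\tau_*$ so small that also $\|Q^0_{t-t_\infty-\tau_*}f_0-f_*\|\le\eta_*/2$. Adding the resulting operators with weights $c_i$, we obtain operators $T_*^\kappa$ and a constant $a_*<\infty$ such that
\[
 \|T_*^\kappa\|\le L,\qquad\|T_*^\kappa f_*-R_*f_*\|\le L\eta_*,\qquad[T_*^\kappa]_{(1,\kappa),\tau_*}\le a_*
\]
for all $\kappa\in(0,1]$ and $p\ge2$.

Put $s_n:=t-t_n-\tau_*>0$. By the continuity of $Q$, there exist $n_*$, $\kappa_*\in(0,1]$, and a neighborhood $\mathcal O$ of $f_0$, such that $\|Q_{s_n}^\kappa f-f_*\|\le\eta_*$ whenever $n\ge n_*$, $\kappa\le\kappa_*$, and $f\in\mathcal O$. In that case,
\begin{equation}\label{z0}
 z_0:=D_{r_0}T_*^\kappa Q_{s_n}^\kappa f\in\cC\qquad\text{and}\qquad\|\Xi z_0\|\ge c_* .
\end{equation}

\noindent\textbf{Step 4. Iteration.}
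Let $\kappa^{1/\xi}\le r\le r_*$, and let $n$ be the largest integer with $r_n\ge m_0^{-1/\xi}r$. If $r_*$ is small enough, then $n\ge n_*$ and $\kappa\le\kappa_*$. Moreover, $\theta_j:=(r_j,\kappa r_j^{-\xi})$ lies in $(0,m_0]^2$ for $0\le j\le n$. Define
\[
 z_{j+1}:=D_M^{-1}T^{\theta_j}z_j\qquad(0\le j<n).
\]
By \eqref{N0}, \eqref{cone}, \eqref{step}, and \eqref{z0},
\[
 N_0(z_n)\ge c_0c_*(\lambda/2)^n .
\]
Since $D_{r_{j+1}}=D_M^{-1}D_{r_j}$, we have $z_n=D_{r_n}\mathbf Tf$, where
\[
 \mathbf T:=\left(D_{r_{n-1}}^{-1}T^{\theta_{n-1}}D_{r_{n-1}}\right)\cdots\left(D_{r_0}^{-1}T^{\theta_0}D_{r_0}\right)T_*^\kappa Q_{s_n}^\kappa .
\]
The durations of the factors add up to $t_n+\tau_*+s_n=t$. Hence \eqref{rules} and \eqref{step} give $[\mathbf T]_{(1,\kappa),t}\le a_*(2a)^n$. Apply this to the translation-invariant seminorm $g\mapsto N_0(D_{r_n}g)=r_n^{d/2}\|G_{r_n}*g\|_\infty$. By \eqref{M},
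\[
 r_n^{d/2}\left\{\E\left(\|G_{r_n}*U_tf\|_\infty^p\right)\right\}^{1/p}
 \ge\frac{c_0c_*}{a_*}\left(\frac\lambda{4a}\right)^n
 \ge\frac{c_0c_*}{a_*}\left(\frac{r_n}{r_0}\right)^\varepsilon .
\]
Finally, $r\le r_n<Mm_0^{-1/\xi}r$, and $\|G_r*g\|_\infty$ is nonincreasing in $r$. The proposition follows.
\end{proof}

\section{Proof of Theorems \ref{th:stat} and \ref{th:decay}}

It remains to pass from peaks to increments, and then from free decay to the stationary state. For the first passage, the point is that a field of bounded energy cannot repeat a high peak many times.

\begin{lemma}\label{lem:inc}
Let $g\in H$ with $\|g\|\le1$, and put $\Phi:=G_1*g$. There is $c>0$, depending only on $d$, such that
\[
 \|\nabla_y\Phi\|_{L^p}\ge c\,\|\Phi\|_\infty^6\qquad\text{for all $|y|\ge1$ and $p\ge d$}.
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $d$. Put $\omega:=\|\nabla_y\Phi\|_\infty$ and $a_j:=|\Phi(x+jy)|$. We have $|\Phi|^2\le G_1*|g|^2$ and $\sup_z\sum_jG_1(z+jy)\lesssim1$. Hence $\sum_ja_j^2\lesssim1$, and
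\[
 a_0^3=\sum_{j\ge0}(a_j^3-a_{j+1}^3)\le\frac32\,\omega\sum_{j\ge0}(a_j^2+a_{j+1}^2)\lesssim\omega .
\]
Thus $\|\Phi\|_\infty^3\lesssim\omega$. By the Cauchy--Schwarz inequality, $\nabla_y\Phi$ and its gradient are bounded by constants. So $\omega\lesssim1$, and $|\nabla_y\Phi|\ge\omega/2$ on a ball whose radius is at least a constant times $\omega$. Therefore $\|\nabla_y\Phi\|_{L^p}\gtrsim\omega^{1+d/p}\gtrsim\omega^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:decay}]
By linearity we may assume that $\|f_0\|=1/2$. Use Proposition \ref{pr:conc} with $\varepsilon/7$ in place of $\varepsilon$. Shrink $\mathcal O$ so that it lies in the unit ball, take $r_*\le1$, and enlarge $p_0$ so that $p_0\ge d\vee(7d/\varepsilon)$. Apply Lemma \ref{lem:inc} to $g=D_rU_tf$ and the vector $y/r$. After rescaling, it reads
\[
 \|\nabla_y(G_r*U_tf)\|_{L^p}\ge c\,r^{-\frac d2+\frac dp}\left(r^{d/2}\|G_r*U_tf\|_\infty\right)^6 .
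\]
By Proposition \ref{pr:conc} with exponent $6p$, the $L^p(\P)$ norm of the right-hand side is at least a constant times $r^{-\frac d2+\frac dp+\frac{6\varepsilon}7}\ge r^{-\frac d2+\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stat}]
The components of $w_r(y)-w_r(0)$ are $\la w,\phi_\alpha\ra$, where $\phi_\alpha:=\{G_r(\cdot-y)-G_r\}e_\alpha$. We have
\[
 \|\phi_\alpha\|\lesssim r^{-d/2}\qquad\text{and}\qquad|\widehat\phi_\alpha(k)|\le2\wedge(|k|\,|y|).
\]
Proposition \ref{pr:upper} therefore gives the upper bound in \eqref{main}. With $\gamma=d+\nu$ it also gives \eqref{second}.

For the lower bound, put
\[
 A(z):=\int_{-2}^{-1}\la U_{s,0}[\rho_1(\cdot-z)],\phi_\alpha\ra\,\d s .
\]
By the Cauchy--Schwarz inequality, $\|A\|_{L^2}^2\le\Gamma(\phi_\alpha)$. The Fourier transform of $A$ is supported in a fixed compact set, so Bernstein's inequality gives $\|A\|_{L^p}\lesssim\|A\|_{L^2}$. Hence
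\[
 \E\left(|\la w,\phi_\alpha\ra|^p\right)\gtrsim\int\E\left(|A(z)|^p\right)\d z .
\]
Given the velocity during the time interval $[-1,0]$, the conditional mean of $A(z)$ is
\[
 \la U_{-1,0}[f^\kappa(\cdot-z)],\phi_\alpha\ra,\qquad\text{where}\quad f^\kappa:=\int_0^1Q_s^\kappa\rho_1\,\d s .
\]
Use Jensen's inequality and translation invariance, and sum over $\alpha$. This gives
\[
 S_p^\kappa(r,y)\gtrsim\E\int\left|\nabla_y(G_r*U_1f^\kappa)(x)\right|^p\d x .
\]
By \eqref{Q}, $f^\kappa\to f^0\ne0$ as $\kappa\downarrow0$. Apply Theorem \ref{th:decay} with $f_0=f^0$ and $t=1$. Since $\kappa\le r_*^\xi$, we have $f^\kappa\in\mathcal O$ once $r_*$ is small enough. The lower bound in \eqref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{th:stat} gives $\underline\zeta_2\ge2-\xi$, and
\[
 -\frac d2\le\frac{\underline\zeta_p}{p}\le\frac{\overline\zeta_p}{p}\le-\frac d2+\varepsilon\qquad\text{for $p\ge p_0(\varepsilon)$}.
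\]
The divergence in $\kappa$ follows from \eqref{Jensen} and \eqref{main}, with $r=\kappa^{1/\xi}$.

By \eqref{upper}, the laws of $w$ are tight in the space of tempered distributions, and all moments of $\la w,\phi\ra$ are bounded uniformly in $\kappa$. These moments therefore converge along any sequence that converges in law. So every limit point is homogeneous, satisfies \eqref{upper}, and satisfies \eqref{main} for all small $r>0$. By \eqref{upper} it is a mean-square continuous field, and \eqref{Jensen} applies to it. Let $r\downarrow0$ to conclude that $\E(|w(y)-w(0)|^p)=\infty$.
\end{proof}

\end{document}
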